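# A homotopical Dold–Kan correspondence for a finite monoid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite monoid $M$ such that the category of $\mathbb ZM$-modules, localized at the homology isomorphisms, is equivalent to the non-negative derived category of abelian groups. In Hubert's terminology, $M$ is a weak homological test category. We also show that no non-empty finite category is a local homological test category. The construction starts from a finitely presented category which simulates its own presentation.

**Keywords.** Dold–Kan theorem, finite monoids, homology types, integrators, test categories.

## Introduction

### Homology types and presheaves

In *Pursuing Stacks* [Gr], Grothendieck asks which small categories can replace $\Delta$ in the Dold–Kan theorem. Write $\mathsf{Hotab}$ for the non-negative derived category of abelian groups. For a small category $A$, the derived colimit is a functor
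$$\mathrm H_A:\widehat A^{\,\mathsf{ab}}\to\mathsf{Hotab}$$
on abelian presheaves. Let $\mathsf{Hotab}_A$ be the localization of $\widehat A^{\,\mathsf{ab}}$ at the morphisms inverted by $\mathrm H_A$. The question is when $\mathsf{Hotab}_A\to\mathsf{Hotab}$ is an equivalence.

Hubert [H1, H2] calls such a category *homologically pseudo-test*. He calls it a *weak homological test category* when the equivalence comes from the adjunction attached to a projective resolution of $\mathbb Z$. He proves this stronger property for test categories satisfying a Whitehead condition, including Joyal's $\Theta$, and for the semi-simplicial, cubical and reflexive globular categories.

### The finite case

Each of these examples has objects of every dimension, and they account for the homology in high degrees. Some test categories have a single object [C], but those examples are infinite monoids. Our main result is that finitely many arrows suffice.

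**Theorem A.** *There is a finite monoid $M$ which is a weak homological test category. In particular, $X\mapsto X\otimes^{\mathrm L}_{\mathbb ZM}\mathbb Z$ induces an equivalence*
$$\mathsf{Hotab}_M\simeq\mathsf{Hotab}.$$
*It comes from a Quillen equivalence, for a model structure on right $\mathbb ZM$-modules whose cofibrations are the monomorphisms and whose weak equivalences are the homology isomorphisms.*

Hubert's remaining notions (local, test and strict) all require the correspondence on the slices. They have no non-empty finite examples.

**Theorem B.** *A non-empty finite category is neither a local homological test category nor a local test category.*

The monoid we obtain is very large, and we do not estimate its order.

### Relation with the homological conjectures

Theorem A rests on the vanishing
$$\operatorname{Ext}^i_{\mathbb ZM}(\mathbb Z,\mathbb ZM)=0\qquad\text{for all } i\geq0.$$
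Over any field, the trivial module of $M$ therefore violates the generalized Nakayama conjecture (see [EM] for this circle of conjectures). Counterexamples to that conjecture were recently given by OpenAI [O2, O3] over $\mathbb F_2(q,H_1,H_2)$. They depend on transcendental parameters. Here we need an example over $\mathbb Z$, with a multiplicative basis, and for the trivial module. We use no result of these papers.

Several ideas come from elsewhere.

- Lifting a bimodule from a Verdier quotient of a directed algebra, and then forming a square-zero extension, is the outline of [O1]. Triangular algebras are used to remove self-extensions in [O2].
- The encoding of a presentation by a directed algebra goes back to [NRS].
- The lifting arguments are those of Neeman [N] and Thomason [T]. Removing their $K$-theoretic obstruction by a tensor factor is in the spirit of Efimov [E].
- Self-simulation comes from cellular automata and tilings [Ga, DRS].
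- One relation in 3.5 is a variant of the relation $yx=0$ of [GS].

### Plan

Section 1 reduces Theorem A to the vanishing above, and Section 2 collects tools. Section 3 constructs a category equivalent to one of its own proper localizations. Sections 4 and 5 turn this equivalence into a complex with zero dual over a finite category. Section 6 removes its self-extensions. Theorems A and B are proved in Sections 7 and 8.

## 1. Integrators on a finite monoid

**1.1.** Abelian presheaves on a monoid $M$ are right $\mathbb ZM$-modules. An *integrator* is a projective resolution $L$ of the trivial left module $\mathbb Z$. It defines an adjunction with non-negative chain complexes,
$$L_!X=X\otimes_{\mathbb ZM}L,\qquad L^*C=\operatorname{Hom}_{\mathrm{Ch}}(L,C).$$
It is a *weak test integrator* if the counit $L_!L^*C\to C$ is always a quasi-isomorphism. In that case both functors preserve weak equivalences, the unit is a weak equivalence, and $M$ is a weak homological test category [H1, §4.2]. We call a module $X$ *acyclic* if $L_!X$ is exact.

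**Proposition 1.2.** *Let $M$ be a finite monoid and $L$ an integrator whose terms are free of finite rank. Then $L$ is a weak test integrator if and only if $M$ has the homology of a point and $\operatorname{Ext}^*_{\mathbb ZM}(\mathbb Z,\mathbb ZM)=0$.*

*Proof.* For $P$ free of finite rank and $V$ an abelian group, we have
$$L_!\operatorname{Hom}_{\mathbb Z}(P,V)\cong\operatorname{Hom}_{\mathbb Z}(\operatorname{Hom}_{\mathbb ZM}(L,P),V).$$
Necessity follows by taking for $C$ the complex $\mathbb Z[0]$ and the cone of its identity.

Conversely, the hypothesis makes $\operatorname{Hom}_{\mathbb ZM}(L,P)$ an exact complex of free abelian groups, hence a contractible one. So $\operatorname{Hom}_{\mathbb Z}(P,V)$ is acyclic. So is any product of such modules, since $L_!$ commutes with products.

Let $K$ be the good truncation in degrees $\geq0$ of the Hom complex $\operatorname{Hom}_{\mathbb Z}(L,C)$. Then $K_0=L^*C$, and $K_n$ is acyclic for $n>0$. The augmentation of $L$ gives a quasi-isomorphism $C\to K$, where $M$ acts trivially on $C$. Both maps $L^*C\to K\leftarrow C$ therefore become quasi-isomorphisms after applying $\operatorname{Tot}(-\otimes_{\mathbb ZM}L)$.

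The evaluation $\operatorname{Tot}(K\otimes_{\mathbb ZM}L)\to C$ restricts on one side to the counit. On the other side it restricts to $C\otimes L_!\mathbb Z\to C$, which is a quasi-isomorphism. ∎

**Corollary 1.3.** *Under these conditions, monomorphisms and homology isomorphisms define a model structure on right $\mathbb ZM$-modules, and $L_!$ is a Quillen equivalence to non-negative complexes with their injective model structure.*

*Proof.* We apply Smith's theorem [Be, Theorem 1.7]. The monomorphisms are generated by a set. As $L_!$ is exact and preserves colimits, the homology isomorphisms form an accessible class, and the injective ones are stable under pushout and transfinite composition.

It remains to check that an epimorphism with injective kernel is a homology isomorphism. This holds because an injective module $X$ is a retract of the acyclic module $\operatorname{Hom}_{\mathbb Z}(\mathbb ZM,X)$. The last assertion follows from 1.1. ∎

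## 2. Complexes over finite pointed categories

**2.1.** A *pointed category* is a category enriched in pointed sets. We call base points *zero*, and assume that identities are non-zero. Posets are made pointed by adjoining zero morphisms. If $C$ is finite, $\mathbb ZC$ is the ring with basis its non-zero morphisms.

Modules are covariant functors, and bimodules are modules over $C^e=C\wedge C^{\mathrm{op}}$. We call $C$ *directed* if its objects can be ordered so that every non-zero, non-identity morphism is strictly increasing.

A *$C$-complex* is a pointed functor from $C$ to finite pointed simplicial sets. We use the same letter for its reduced chains, in the derived category of $\mathbb ZC$. In Sections 2 to 7, the symbols $\operatorname{Hom}$, $\operatorname{End}$ and $\otimes$ are derived, whereas $\wedge_C$ is the strict coend. The Künneth formula holds for $\operatorname{Hom}$ over $C\wedge C'$, because our complexes are bounded and have projective resolutions of finite type.

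Put $T^\vee=\operatorname{Hom}_C(T,\mathbb ZC)$. We say that $T$ has *infinite grade* if $T^\vee=0$, and is *exceptional* if $\operatorname{End}(T)\simeq\mathbb Z$.

**2.2.** The $C$-complexes form a pointed cofibration category, with monomorphisms and objectwise weak equivalences. Inverting suspension in its homotopy category gives a triangulated category $\mathrm{SW}(C)$. After suspension, any of its morphisms is represented by an actual map, provided the target is replaced by a weakly equivalent complex [He, Br]. Chains and external smash products are exact.

Let $D$ be finite and directed. Every $D$-complex is weakly equivalent to a finite cell complex. Its fibrant replacement by horn filling is a filtered union of $D$-complexes weakly equivalent to it. Hence $\mathrm{SW}(D)$ is the homotopy category of $\operatorname{Perf}D$, the ∞-category of pointed functors from $D$ to finite spectra. We write $\operatorname{Mod}D$ for pointed functors to all spectra.

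We work with spectra in Sections 3 and 4 for this reason: it ensures that our chain complexes come from finite sets.

**2.3.** Fix a large integer $\nu$. Let $\square$ be the poset of subsets of $\{1,\dots,\nu\}$, and $J$ the poset of non-empty subsets. For a $C$-complex $X$ and $K\in J$, let $X_K$ be the set of simplices $\Delta^K\to X$. Put $X_\varnothing=*$.

If $\nu>\dim X$, evaluation is a weak equivalence
$$\operatorname*{hocolim}_{K\in J^{\mathrm{op}}}X_K\simeq\int^{K}\Delta^K_+\wedge X_K\longrightarrow X.\tag{2.3.1}$$
Indeed, $J^{\mathrm{op}}\to\Delta_{\leq\nu-1}^{\mathrm{op}}$ is homotopy cofinal [L, Lemma 1.2.4.17], and the homotopy colimit over the latter category is the $(\nu-1)$-skeleton.

Let $U$ be the $\square$-complex with value $S^0$ at $\varnothing$ and $*$ elsewhere. It is perfect and exceptional. The face operators make
$$X^\square(K,K')=X_{K\smallsetminus K'}$$
a functor from $C\wedge\square^e$ to finite pointed *sets*, contravariant in $K$ and covariant in $K'$.

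**Lemma 2.4.** *If $\nu>\dim X$, then*
$$X^\square\otimes_\square U\simeq X[1]\otimes U,\qquad\operatorname{Hom}_\square(U,X^\square)\simeq X[1]\otimes U^\vee.$$

*Proof.* Use the Koszul resolution of $U$. At $K'$, the first complex is the total cofibre of the cube $K\mapsto X_{K\smallsetminus K'}$. If $K'\neq\varnothing$, this cube is constant in one direction, so the total cofibre is zero. If $K'=\varnothing$, it is $X[1]$ by (2.3.1).

At $K$, the second complex is the total fibre of $K'\mapsto X_{K\smallsetminus K'}$. It vanishes unless $K$ is the full set, where it is $X[1-\nu]$. Likewise, $U^\vee$ is $\mathbb Z[-\nu]$, placed at the full set. ∎

**2.5.** Let $R$ be a finite pointed category and $X$ an $R$-bimodule of finite pointed sets. Let $C=R\vee X$ be the pointed category in which two elements of $X$ compose to zero. We regard $R$-complexes as $C$-complexes on which $X$ acts by zero.

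For an $R$-complex $T$, put $T^{(n)}=X^{\otimes_Rn}\otimes_RT$. The functor $X\otimes_R-$ gives maps of right $R$-modules
$$\kappa_n:\operatorname{Hom}_R(T^{(n)},\mathbb ZR)\to\operatorname{Hom}_R(T^{(n+1)},X).$$

**Lemma 2.6.**

1. *If $I$ is an $R$-complex and $\operatorname{Hom}_R(T^{(n)},I)=0$ for $n>0$, then $\operatorname{Hom}_C(T,I)\simeq\operatorname{Hom}_R(T,I)$.*
2. *If $\operatorname{Hom}_R(T,X)=0$ and every $\kappa_n$ is invertible, then $T$ has infinite grade over $C$.*

*Proof.* We use the classical resolution over a trivial extension (compare [PR]). Splicing the triangles
$$T^{(n+1)}\to\mathbb ZC\otimes_RT^{(n)}\to T^{(n)}$$
filters $T$, with increasingly connected layers $\mathbb ZC\otimes_RT^{(n)}[n]$. For bounded $I$, the complex $\operatorname{Hom}_C(T,I)$ thus has a filtration, finite in each degree, with layers $\operatorname{Hom}_R(T^{(n)},I)[-n]$. This proves (1).

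For $I=\mathbb ZC=\mathbb ZR\oplus X$, the first differential of the spectral sequence is $\pm\kappa_n$ on the first summand and zero on the second. Under the hypotheses of (2), the next page vanishes. ∎

## 3. A category which simulates itself

*In this section, categories are small, stable, idempotent complete ∞-categories. Their modules are exact functors to spectra. Equalities of morphisms are meant up to homotopy.*

**3.1.** We use three operations: adjoining a morphism (a *generator*), adjoining a nullhomotopy of a morphism (a *relation*), and inverting a morphism. They are pushouts, so they can be performed in any order in which they make sense. Their universal properties give the following rules.

- A generator $x$ cancels with a relation $x-a$, if $a$ does not involve $x$.
- A generator or a relation between direct sums amounts to the family of its components.
- A relation can be composed with an isomorphism.

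Let $\mathcal H$ be freely generated by objects $V,W$ and endomorphisms $z_V,z_W$. Put $G=V\oplus W$ and $z=z_V\oplus z_W$, and let $e$ be the projector onto $V$.

A *system* is obtained from $\mathcal H$ by adjoining finitely many endomorphisms of $G$ and *the same number* of relations. The relations are non-commutative integer polynomials in $e$, $z$ and the generators. The ring spectrum $\operatorname{End}(G)$ is connective, and its $\pi_0$ is the ordinary ring with this presentation. So every endomorphism of $G$ is given by a polynomial.

The *size* of a system is its number of generators, plus the number of additions, subtractions and multiplications in a program computing its relations. Intermediate results may be reused.

**3.2.** Two reductions will be useful.

First, let $f,f'$ be idempotents of $G$ in a system. Adjoining a generator $x:fG\to f'G$ and a relation $\rho:fG\to f'G$ again gives a system. Indeed, we can adjoin $\tilde x:G\to G$, put $x=f'\tilde xf$, and impose $\tilde x-x+\rho$. Several such pairs can be adjoined at once.

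Second, put $x_0=1$, $x_1=e$, $x_2=z$. A *quadratic system of order $m$* has generators $x_i$ and relations $\sum_{j,k<m}c_{ijk}x_jx_k$, for $3\leq i<m$, with $c_{ijk}\in\{0,1,-1\}$. A system of size $\ell$ is equivalent to a quadratic one of order $O(\ell)$. To see this, give each instruction of the program a generator and a defining relation, after copying repeated arguments. The order can then be increased at will, using relations $x_ix_0$.

**Lemma 3.3.** *There is a system $\mathcal H_1$, freely generated by two objects $V_1,W_1$ and one endomorphism of each, in which $G\cong G_1\oplus G_1\oplus V_1$ for $G_1=V_1\oplus W_1$.*

*Proof.* Adjoin to $\mathcal H$ generators $x:W\to V$, $y:V\to W$, $s:W\to W$, and relations
$$z_Vx,\qquad yz_V-sy,\qquad yx-1.$$
This is a system by 3.2. The generators $x,y$ and the last relation amount to a splitting $V\cong W\oplus V_1$.

Write $z_V=(z_{ab})$ in this splitting. The other relations have components $z_{11}$, $z_{21}$, $z_{11}-s$ and $z_{12}$. After cancellation, only the generators $z_W$ and $z_{22}$ remain.

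Repeat the construction with the roles of the objects exchanged, so that $W\cong V_1\oplus W_1$. Then $G\cong V_1^3\oplus W_1^2$. ∎

**Proposition 3.4.** *For $r\geq2$ there is a system $\mathcal U_r$ of size $O(r^2)$ with the following property. Every quadratic system of order $2^r$ is equivalent to a category obtained from $\mathcal U_r$ by inverting two endomorphisms of $G$.*

*Proof.* Put $n=3r$. Apply Lemma 3.3 $n$ times, each time in the first copy of the latest object $G_j$. Each step evaluates the same polynomials in a new corner. By 3.2 we obtain a system $\mathcal H_n\simeq\mathcal H$ of size $O(n)$. Let $G_n,e_n,z_n$ correspond to $G,e,z$ under this equivalence. The object $G$ has a summand $G_n^\Omega$, where $\Omega=\{0,1\}^n$.

*Operations on $G_n^\Omega$.* Let $\varepsilon^j_{ab}$, for $a,b\in\{0,1\}$, be the matrix units of $G_j\oplus G_j\subset G_{j-1}$. The operation
$$\beta_j(x)=x+\varepsilon^j_{10}\,x\,\varepsilon^j_{01}$$
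duplicates an endomorphism of $G_j$. So $\beta_1\cdots\beta_n$ sends endomorphisms of $G_n$ to scalar matrices. In particular it computes the projector $P$ onto $G_n^\Omega$.

The elements $E^j_{ab}=P\cdot\beta_1\cdots\beta_{j-1}(\varepsilon^j_{ab})$ are the matrix units for the $j$-th coordinate of $\Omega$. Together they cost $O(n^2)$ operations.

Write $\Omega=I^3$ with $I=\{0,\dots,2^r-1\}$, and regard diagonal matrices as functions on $\Omega$. Each of the following costs $O(n)$ further operations.

- The diagonal part of an endomorphism of $G$: apply $x\mapsto E^j_{00}xE^j_{00}+E^j_{11}xE^j_{11}$ for every $j$.
- The sum $\Sigma_{ab}$ of a function over the factors $a,b$ of $I^3$: apply $x\mapsto x+FxF$, with $F=E^j_{01}+E^j_{10}$, for every coordinate $j$ in these factors.
- The indicator $\delta_i$ of $(i,i,i)$ for $i=0,1,2$, and the indicator $\delta$ of $\{(i,i,i):i\geq3\}$.

*The system.* Adjoin generators $\tilde x,\tilde c^+,\tilde c^-$, with diagonal parts $x,c^+,c^-$. Put $y=\delta x+\delta_0+\delta_1e_n+\delta_2z_n$. Define $\mathcal U_r$ by the three relations
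$$\tilde c^\pm-(c^\pm)^2,\qquad\tilde x-\delta x+\delta\,\Sigma_{23}\big((c^+-c^-)\,\Sigma_{13}(y)\,\Sigma_{12}(y)\big).$$

Take components and cancel. Over $\mathcal H_n$ there remain generators $c^\pm_{ijk}$, with relations $c^\pm_{ijk}(1-c^\pm_{ijk})$, and generators $x_i=x(i,i,i)$ for $i\geq3$, with relations
$$\sum_{j,k}(c^+_{ijk}-c^-_{ijk})\,x_jx_k,\qquad\text{where }(x_0,x_1,x_2)=(1,e_n,z_n).$$

Inverting $c^\pm_{ijk}$ turns its relation into $1-c^\pm_{ijk}$. The generator then cancels and takes the value $1$. Inverting $1-c^\pm_{ijk}$ gives the value $0$ instead. We can thus prescribe all the coefficients, by inverting two diagonal matrices extended by the identity outside $G_n^\Omega$. ∎

**3.5.** For $\lambda\in\{0,1\}$, define a system $\mathcal B_\lambda$ as follows. Adjoin to $\mathcal H$ endomorphisms $p_V,p_W$ of $V,W$, and put
$$p=p_V\oplus p_W,\qquad q=1-p,\qquad w=1+\lambda qzp.$$
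Impose the relation $qwp$ on $V$ and on $W$. Then, if $y_i$ and $\rho_i$ are the generators and relations of $\mathcal U_r$, adjoin the $y_i$ with relations
$$y_i-p(y_i-\rho_i)p.$$

Inverting $p$ and $w$ cancels $p$, with value $1$, and gives $\mathcal U_r$. On the other hand, $\mathcal B_\lambda$ has size $O(r^2)$. We fix $r$ so large that $\mathcal B_\lambda$ is equivalent to a quadratic system of order $2^r$. By Proposition 3.4 there is a finite set $\Sigma_\lambda$ of endomorphisms of $G$, containing $p$ and $w$, such that
$$\mathcal B_\lambda[\Sigma_\lambda^{-1}]\simeq\mathcal B_\lambda.\tag{3.5.1}$$

Let $B_\lambda$ be the ring spectrum $\operatorname{End}(G)$. In $B_0$, the element $p$ is idempotent. In $B_1$, we have the following orthogonality instead.

**Lemma 3.6.** *Let $N,N'$ be $B_1$-modules. If $p,w$ are invertible on $N$ and $q,w$ are invertible on $N'$, then $\operatorname{Hom}(N,N')=0$.*

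*Proof.* It suffices to show that
$$\Theta=B_1[q^{-1},w^{-1}]\otimes_{B_1}B_1[p^{-1},w^{-1}]$$
vanishes. It is connective, so we may first tensor with $\mathbb Z$. Then $B_1$ becomes a semi-free dg algebra over $\mathbb Ze\times\mathbb Z(1-e)$.

Its standard bimodule resolution expresses $\Theta$ as a twisted complex. There is one term $\Theta_0$, one term for each of $p,z,y_i$, and one term for each relation. The maps from relations to generators are the non-commutative partial derivatives. On homology, $p$ acts as $0$ through the left factor and as $1$ through the right factor.

This complex is filtered by the cones of three maps:

- the map from the term of $p$ to $\Theta_0$, given by $p\otimes1-1\otimes p$;
- the map from the term of $qwp$ to that of $z$, given by $q^2\otimes p^2$;
- the map from the remaining relations to the terms of the $y_i$, which is the identity plus terms beginning with $p$ in the left factor.

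On homology these maps are $-1$, $1$ and $1$. ∎

**3.7.** We now combine the two systems. Let $\mathcal M$ be the category of modules over $B=B_0\otimes B_1$, and let $c$ be the idempotent $p\otimes1$. Let $\mathcal M'\subset\mathcal M$ consist of the modules on which $\Sigma_0\otimes1$ and $1\otimes\Sigma_1$ are invertible. By (3.5.1) there is an equivalence
$$Q:\mathcal M\xrightarrow{\ \sim\ }\mathcal M'.$$
It preserves finiteness of the underlying spectrum.

Let $\mathcal M''\subset\mathcal M$ consist of the modules on which the following finitely many elements are invertible:
$$c\sigma c+1-c\quad(\sigma\in\Sigma_0\otimes1\ \text{ or }\ \sigma\in1\otimes\Sigma_1),\qquad c+(1-c)(1\otimes q),\qquad c+(1-c)(1\otimes w).$$
As $c=1$ on $\mathcal M'$, we have $\mathcal M'\subset\mathcal M''$.

**Proposition 3.8.** *The right adjoint $\Gamma:\mathcal M''\to\mathcal M'$ of the inclusion satisfies $\pi_*\Gamma N=c\,\pi_*N$. In particular, it preserves sums.*

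*Proof.* As a $B_1$-module, $N$ splits as $cN\oplus(1-c)N$. The set $\Sigma_1$ is invertible on the first summand, and $q,w$ are invertible on the second.

By Lemma 3.6, the $B$-linear map
$$\operatorname{Hom}_{B_1}(B_1[\Sigma_1^{-1}],N)\to N$$
identifies the homotopy of its source with $c\,\pi_*N$. There an element $\sigma\in\Sigma_0\otimes1$ acts as $c\sigma c$, hence invertibly. So the source lies in $\mathcal M'$, and it has the universal property of $\Gamma N$. ∎

**3.9.** Let $N_0$ be a $B$-module with underlying spectrum $\mathbb S$ on which, in both factors, $e$ acts by $1$ and $z,p,y_i$ act by $0$. It exists because all the relations vanish at these values. It belongs to $\mathcal M''$, and $\Gamma N_0=0$.

Put $N_n=Q^nN_0$ and $N_{-1}=0$. All these modules have finite underlying spectrum, lie in $\mathcal M''$, and satisfy
$$QN_n=N_{n+1},\qquad Q^{-1}\Gamma N_n=N_{n-1}\qquad(n\geq0).\tag{3.9.1}$$

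## 4. Passage to a directed category

**4.1.** Let $\mathcal K$ be a set of compact objects in a compactly generated stable ∞-category. Its right orthogonal $\mathcal K^\perp$ is reflective and closed under sums. By [N, Theorem 2.1], the compact objects of $\mathcal K^\perp$ form the idempotent completion of the Verdier quotient of the original compact objects by $\mathcal K$.

**Lemma 4.2.** *There are a finite directed pointed category $D$, an object $d$ of $D$, a finite set $\mathcal K\subset\operatorname{Perf}D$ and an equivalence $\mathcal M\simeq\mathcal K^\perp$, under which $N(d)=(1-c)(e\otimes e)N$.*

*Proof.* Consider a stable category $\mathcal C$ whose modules have been presented as some $\mathcal K^\perp\subset\operatorname{Mod}D$. Say that $a\in\mathcal C$ *lifts* if $N\mapsto N(a)$ is corepresented by an object of $\operatorname{Perf}D$. By 4.1, a morphism $\phi:a\to b$ between objects which lift is itself corepresented by a morphism of $\operatorname{Perf}D$. We show that such presentations survive our operations.

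To invert $\phi$, add the cone of the corepresenting morphism to $\mathcal K$.

A nullhomotopy of $N(\phi)$ is a section of $\operatorname{fib}N(\phi)\to N(a)$. Up to a shift, this last map is $\operatorname{Hom}(F,N)\to\operatorname{Hom}(F',N)$, with $F$ a $D$-complex and $F'$ perfect. Adjoin to $D$ a copy of the poset $J$, with $F_K(x)$ as the set of morphisms from $K\in J$ to $x\in D$. The result is finite and directed.

A module over it consists of a $D$-module $N$, a diagram $(Y_K)_{K\in J}$ and compatible maps $Y_K\to\operatorname{Hom}(F_K,N)$. Require that $N\in\mathcal K^\perp$ and that the transition maps of $(Y_K)$ be invertible. Since $J$ is contractible, (2.3.1) identifies the extra data with a spectrum $Y$ and a map $Y\to\operatorname{Hom}(F,N)$. Require also that $Y\to\operatorname{Hom}(F',N)$ be invertible. The extra data are now exactly the desired section.

All these requirements express orthogonality to finitely many perfect modules, and objects which lifted before still lift. So we can adjoin relations. We can also adjoin generators, since a morphism $a\to b$ is a nullhomotopy of the zero map $a\to b[1]$.

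Starting with two isolated objects, we obtain presentations for $\mathcal B_0$ and $\mathcal B_1$. Their smash product presents $\mathcal M$.

Finally, put $f=(1-c)(e\otimes e)$. Adjoin two isolated objects $d,d'$ and generators $i,i'$ from them to $G\otimes G$. Invert
$$(fi,(1-f)i'):d\oplus d'\to G\otimes G.$$
The images of $f$ and $1-f$ now lift, so we may impose the relations $(1-f)i$ and $fi'$ with these images as targets. Altogether we have only adjoined isomorphic copies of two existing objects. This does not change $\mathcal M$. ∎

**4.3.** For an object $Z$ of a triangulated category, put $Z_1=Z\oplus Z[1]$ and $Z_0=Z[1]\oplus Z[2]$. The *standard pair* on $Z$ consists of the map $Z_1\to Z_0$ which is the identity on $Z[1]$, and the map $Z_1[2]\to Z_0$ which is the identity on $Z[2]$. All their other components are zero.

**Proposition 4.4.** *There are a finite directed pointed category $D$, an object $d$, objects $T_n\in\mathrm{SW}(D)$ for $n\geq0$, and maps*
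$$f:X_1\to X_0,\qquad g:X_1[2]\to X_0$$
*in $\mathrm{SW}(D^e)$, with the following properties, where $T_{-1}=0$.*

1. *$T_0(d)\simeq\mathbb S$, and $T_n(d)=0$ for $n>0$.*
2. *Over $\mathbb ZD$, the complex $\operatorname{End}(T_n)$ has $H^0=\mathbb Z$ and no negative cohomology.*
3. *Over $\mathbb ZD$, the functor $-\otimes_DT_n$ takes $(f,g)$ to the standard pair on $T_{n+1}$, and $\operatorname{Hom}_D(T_n,-)$ takes it to the standard pair on $T_{n-1}^\vee$.*

*Proof.* Start with the category $D$ of Lemma 4.2. Both $\mathcal M$ and $\mathcal M''$ are orthogonals of finite sets $\mathcal K,\mathcal K''\subset\operatorname{Perf}D$. Let $\ell,\ell''$ be the corresponding localizations of $\operatorname{Mod}D$, and $\gamma,\gamma''$ the fibres of their units. We identify bimodules with colimit-preserving endofunctors, and put $\mathcal X=Q\ell$.

*The bimodule $\mathcal X$ is compact in a localization.* The construction
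$$F\longmapsto\ell''F\times_{\ell''F\ell}F\ell$$
is a localization of the category of bimodules, whose unit has fibre $\gamma''F\gamma$. Its kernel is generated by the perfect bimodules $K''\otimes\operatorname{Hom}(K,-)$, for $K\in\mathcal K$ and $K''\in\mathcal K''$. The bimodule $\mathcal X$ is local.

The values of $\mathcal X$ on representables are compact in $\mathcal M'$, hence in $\mathcal M''$ by Proposition 3.8. For $x\in D$, the functor $N\mapsto(QN)(x)$ is corepresented by a compact object of $\mathcal M$. It is therefore compact among colimit-preserving functors from $\mathcal M$ to spectra.

As $D$ is finite and directed, mapping spectra of bimodules are finite limits of one-sided mapping spectra. So $\operatorname{Hom}(\mathcal X,\ell''F)$, $\operatorname{Hom}(\mathcal X,F\ell)$ and $\operatorname{Hom}(\mathcal X,\ell''F\ell)$ all preserve sums in $F$. Thus $\mathcal X$ is compact in the localization. By 4.1, it is the image of an idempotent $\pi$ of a perfect bimodule $Y$, in the Verdier quotient.

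Write $F^R$ for the right adjoint of $F$. The functors $F\mapsto FN_n$ and $F\mapsto F^RN_n$ kill $\gamma''F\gamma$, because $N_n\in\mathcal M''$. By (3.9.1), the images of $\pi$ on $YN_n$ and on $Y^RN_n$ are $N_{n+1}$ and $N_{n-1}$.

*Duality.* The $D$-modules $N_n$ are perfect, since they have finite underlying spectrum as $B$-modules. Let $T_n=N_n^*$ be their objectwise Spanier–Whitehead duals, which are $D^{\mathrm{op}}$-modules.

Property (1) follows from Lemma 4.2. For (2), the complex in question is $\mathbb Z\otimes\operatorname{End}_B(N_0)$, as $Q$ is fully faithful. This is the endomorphism complex of the discrete module $\mathbb Z$ over the connective ring $\mathbb Z\otimes B$.

The formula $F^\dagger(T)=(F(T^*))^*$ defines an anti-equivalence between perfect bimodules over $D$ and over $D^{\mathrm{op}}$. For $P$ perfect we have, naturally,
$$F^\dagger T_n=(FN_n)^*,\qquad\operatorname{Hom}(T_n,F^\dagger P)=\operatorname{Hom}(P^*,F^RN_n).$$
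Also $\operatorname{Hom}(P^*,N_{n-1})=\operatorname{Hom}(T_{n-1},P)$.

Rename $D^{\mathrm{op}}$ as $D$. Consider the quotient of $\mathrm{SW}(D^e)$ by the bimodules killed by all the functors in (3). In its idempotent completion, the image $Z$ of $\pi^\dagger$ is sent by these functors to $T_{n+1}$ and $T_{n-1}^\vee$.

The object $Z\oplus Z[1]$ is the cone of $1-\pi^\dagger$, so it lies in the quotient itself. Writing the two maps of the standard pair on $Z$ as fractions with a common denominator gives $f$ and $g$. ∎

## 5. A complex of infinite grade

The object $Z$ above need not come from a perfect bimodule. We get around this with a periodic factor.

**5.1.** Let $E$ be the pointed category with objects $0,1$ and arrows $\alpha:0\to1$, $\beta:1\to0$, whose two composites are zero. Let $S$ have value $S^0$ at $0$ and $*$ at $1$. Its resolution
$$\cdots\to E(0,-)\to E(1,-)\to E(0,-)\to S$$
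gives
$$\operatorname{Hom}(S,E(0,-))=0,\qquad\operatorname{Hom}(S,E(1,-))=\mathbb Z,\qquad\operatorname{End}(S)=\bigoplus_{j\geq0}\mathbb Z[-2j].$$
The middle group is generated by the inclusion. The periodicity class $\tau:S[-2]\to S$ has a perfect cone. The right module $S^\vee$ has rank one, and by symmetry it has the same endomorphism complex as $S$.

Consider the map of bimodules $E(0,-)\wedge E(-,1)\to E$ sending the generator to $\beta$. Its kernel and its cokernel are both isomorphic to $\bar E=E/\beta$. Its cone $\Xi$ therefore fits into a triangle of $\mathrm{SW}(E^e)$,
$$\Xi\to\bar E\xrightarrow{\ t\ }\bar E[2].$$
Both $-\otimes_ES$ and $\operatorname{Hom}_E(S,-)$ kill $E(0,-)\wedge E(-,1)$. Hence
$$\Xi\otimes_ES\simeq S,\qquad\operatorname{Hom}_E(S,\Xi)\simeq S^\vee.\tag{5.1.1}$$

**Proposition 5.2.** *There are a finite pointed category $C$ and a map of $C$-complexes $u:T\to I$ such that:*

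1. *$T$ has infinite grade;*
2. *$\operatorname{Hom}(T,I)\simeq\mathbb Z$, generated by $u$;*
3. *some value of $T$ is stably a sphere.*

*Proof.* Take the fibre of
$$f\wedge1+(g\wedge1)(1\wedge t):X_1\wedge\bar E\to X_0\wedge\bar E,$$
and represent one of its suspensions by a $(D\wedge E)^e$-complex $X$. If $(f,g)$ is replaced by the standard pair on $Z$, this map becomes the direct sum of an identity and of $1_Z\otimes t$. Its fibre is then $Z\otimes\Xi$.

Put $R=D\wedge E\wedge\square$ and $\hat T_n=T_n\wedge S\wedge U$. By Proposition 4.4(3), formula (5.1.1) and Lemma 2.4, there is an integer $k$ such that
$$X^\square\otimes_R\hat T_n\simeq\hat T_{n+1}[k],\qquad\operatorname{Hom}_R(\hat T_n,X^\square)\simeq\hat T_{n-1}^\vee[k].\tag{5.2.1}$$
Let $C=R\vee X^\square$. We check the hypotheses of Lemma 2.6(2) for $\hat T_0$. The first one follows from $T_{-1}=0$.

By (5.2.1), up to shifts and isomorphisms, $\kappa_n$ is an endomorphism of $\hat T_n^\vee$. By Proposition 4.4(2), paragraph 5.1 and the Künneth formula, the endomorphism complexes of $\hat T_n$ and $\hat T_n^\vee$ have $H^0=\mathbb Z$ and no negative cohomology. So $\kappa_n$ is an integer $a$ times an isomorphism.

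Let $\phi:\hat T_n\to P$ be the canonical map to the cone of $1\otimes\tau\otimes1$. As $P$ is perfect, $X^\square\otimes\phi$ is the image of $\phi$ under $\kappa_n\otimes_RP$. It is therefore divisible by $a$.

On the other hand, put $T'=\hat T_{n+1}[k]$. The map $X^\square\otimes\phi$ is the canonical map from $T'$ to the cone of some map $T'[-2]\to T'$. Since $T'$ has no negative self-extensions, it generates the infinite cyclic group of maps from $T'$ to this cone. Hence $a=\pm1$, and $\hat T_0$ has infinite grade over $C$.

Now put $I=D(-,d)^*\wedge E(1,-)\wedge U$. Then $\operatorname{Hom}_R(\hat T_n,I)$ is dual to $T_n(d)$. It vanishes for $n>0$. For $n=0$ it is $\mathbb Z$, generated by a smash product of three maps, hence by a map of $\mathrm{SW}(R)$. Represent a suspension of this map by $u:T\to I$. Lemma 2.6(1) gives (2), and the object $(d,0,\varnothing)$ gives (3). ∎

## 6. Removing the self-extensions

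**6.1.** Let $C$ be a finite pointed category, $F$ a $C^e$-complex and $v:F\wedge_CZ\to Z'$ a map of $C$-complexes. We *glue* these data as follows.

The category $C^\sharp$ contains disjoint copies of $C\wedge J$ and $C$. The morphisms from $(x,K)$ to $y$ are the elements of $F(x,y)_K$, and all morphisms in the other direction are zero. The $C^\sharp$-complex $Z^\sharp$ has values $Z(x)\wedge\Delta^K_+$ and $Z'(y)$. The new morphisms act by evaluation followed by $v$.

By (2.3.1), derived induction takes the first component of $Z^\sharp$ to a module with second component $F\otimes_CZ$. Write $\bar v:F\otimes_CZ\to Z'$ for the map induced by $v$. We get a triangle
$$\operatorname{ind}(Z\wedge\Delta^\bullet_+)\to Z^\sharp\to(0,\operatorname{cone}\bar v).$$
Since $J$ is contractible, this has two consequences.

(a) $\operatorname{End}(Z^\sharp)$ is the fibre of the map
$$\operatorname{End}(Z)\oplus\operatorname{End}(Z')\to\operatorname{Hom}(F\otimes_CZ,Z'),\qquad(a,b)\mapsto\bar v(1\otimes a)-b\bar v.$$

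(b) If $Z$ has infinite grade, and $\operatorname{Hom}(\operatorname{cone}\bar v,-)$ kills $\mathbb ZC$ and all the $F_K$, then $Z^\sharp$ has infinite grade.

**Lemma 6.2.** *Let $T$ be a $C$-complex such that some value $Y=T(d)$ is stably a sphere. Let $Z_1$ be an exceptional $C_1$-complex. Let $H\to C_1$ be a map of bimodules of finite pointed sets, inducing an isomorphism*
$$\operatorname{End}(Z_1)\to\operatorname{Hom}(H\otimes_{C_1}Z_1,Z_1).$$
*Then $Z=Z_1\wedge T$ has a gluing $Z^\sharp$ which is exceptional.*

*Suppose moreover that $T$ and $H\otimes_{C_1}Z_1$ have infinite grade, and that $H$ is projective as a left module. Then $Z^\sharp$ has infinite grade.*

*Proof.* Put $P=C(d,-)$ and $P'=C(-,d)$. Composition in $C$ and the action on $T$ give maps
$$Y\wedge C\leftarrow Y\wedge P\wedge P'\to T\wedge P'.$$
Let $F_0$ be their double mapping cylinder. Then $F_0\wedge_CT$ is the double mapping cylinder of
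$$Y\wedge T\leftarrow Y\wedge P\wedge Y\to T\wedge Y.$$

The symmetry of $Y\wedge Y$ is stably $\pm1$. So, up to a shift, this diagram is isomorphic in $\mathrm{SW}(C)$ to $T\leftarrow P\to T$, where both arrows are the same generator of $\operatorname{Hom}(P,T)$. There is thus a folding map which is the identity on both ends. After suspending $F_0$, represent it by an actual map $v_0:F_0\wedge_CT\to T'$.

Let $F$ be the same suspension of the double mapping cylinder of
$$C_1\wedge Y\wedge C\leftarrow H\wedge Y\wedge P\wedge P'\to H\wedge T\wedge P'.$$
The map $F\to C_1\wedge F_0$ and $v_0$ give a map $v:F\wedge_{C_1\wedge C}Z\to Z_1\wedge T'$. We glue along $v$.

Write $HZ_1=H\otimes_{C_1}Z_1$. Up to a shift, $\bar v$ is the folding map to $Z$ from the homotopy pushout of
$$Z_1\otimes T\leftarrow HZ_1\otimes P\to HZ_1\otimes T.$$

Let $A=H^*\operatorname{End}(T)$, and let $\epsilon:A\to\mathbb Z$ be its action on the homology of $T(d)$. Since $\epsilon$ is onto, the Mayer–Vietoris sequence and the hypothesis on $H$ identify the cohomology of $\operatorname{Hom}(F\otimes Z,Z)$ with $A\times_{\mathbb Z}A$. The map of 6.1(a) becomes
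$$A\oplus A\to A\times_{\mathbb Z}A,\qquad(a,b)\mapsto(a-b,\ \epsilon(a)-b).$$
It is onto, with kernel $\mathbb Z$. So $Z^\sharp$ is exceptional.

The first end of the pushout is a section of $\bar v$. Hence $\operatorname{cone}\bar v$ is a shift of $HZ_1\otimes\operatorname{cone}(P\to T)$. Each $F_K$ is a wedge of external smash products whose first factor is $C_1$ or $H$. The last assertion follows from 6.1(b) and the Künneth formula. ∎

**Proposition 6.3.** *Some finite pointed category carries an exceptional complex of infinite grade.*

*Proof.* Take $u:T\to I$ as in Proposition 5.2, and regard it as a complex over $C\wedge\{0<1\}$. Apply the first part of Lemma 6.2 to this complex, with the one-point category, $S^0$ and the identity as auxiliary data. Call the resulting category $C_1$ and the resulting exceptional complex $Z_1$.

Fix $K\in J$. For $a=0,1$, let $i_a:C\to C_1$ be the functor $x\mapsto(x,a,K)$. There is a natural transformation $i_0\to i_1$, and $i_0^*Z_1\to i_1^*Z_1$ is weakly equivalent to $u$. Both restrictions $i_a^*$ send representables to representables or to zero.

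Let $H$ be the bimodule of the functor $i_{1!}i_0^*$. It is projective as a left module. It maps to $C_1$ through $i_{1!}i_0^*\to i_{1!}i_1^*\to\mathrm{id}$. By adjunction,
$$\operatorname{Hom}_{C_1}(H\otimes_{C_1}Z_1,N)\simeq\operatorname{Hom}_C(T,i_1^*N).$$

For $N$ representable, this vanishes, because $T$ has infinite grade. For $N=Z_1$ it is $\mathbb Z$, generated by $u$, which is the image of the identity of $Z_1$. So both parts of Lemma 6.2 apply to $T$, $Z_1$ and $H$. ∎

## 7. The finite monoid

**Proposition 7.1.** *There are a finite pointed category $C^+$ and an object $s$ such that:*

1. *the only non-zero morphism with target $s$ is $1_s$;*
2. *the module $\mathbb Z_s$, equal to $\mathbb Z$ at $s$ and to zero elsewhere, has infinite grade.*

*Proof.* Let $Z$ be an exceptional $C$-complex of infinite grade. Let $C^+$ contain disjoint copies of $\square$ and $C\wedge\square$, with $Z^\square$ as the bimodule of morphisms from the first to the second. Take $s=\varnothing$ in the first copy, so that (1) holds.

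By Lemma 2.4 there is a triangle
$$(0,Z[1]\otimes U)\to\operatorname{ind}U\to\mathbb Z_s.$$
Since $Z$ has infinite grade, $\operatorname{Hom}(\mathbb Z_s,-)$ kills the representables of $C\wedge\square$. On the sum of the other representables, it is the fibre of
$$\kappa:U^\vee\to\operatorname{Hom}(Z^\square\otimes_\square U,Z^\square)\simeq\operatorname{End}(Z)\otimes U^\vee\simeq U^\vee.$$
This map is multiplication by an integer. After tensoring with the perfect module $U$, it sends the identity of $U$ to the identity of the exceptional object $Z[1]\otimes U$. So the integer is $\pm1$. ∎

**7.2.** We finish with the classical operation of adjoining constant maps. In the ring $\mathbb ZC^+\times\mathbb Z$, consider the finite subset
$$M=\{(1,1),\ (1_s,0)\}\cup\{(m+1_s,0): m\text{ a morphism of }C^+,\ m\neq0,1_s\}.$$
For $m,m'\neq 0,1_s$ we have $1_sm'=0$. So the product $(m+1_s)(m'+1_s)$ equals $m+1_s$ if $m$ has source $s$, and $mm'+1_s$ otherwise. Products with $1_s$ are computed in the same way, and $M$ is a multiplicative submonoid.

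It is also a $\mathbb Z$-basis of the ring. Hence
$$\mathbb ZM\cong\mathbb ZC^+\times\mathbb Z.$$

*Proof of Theorem A.* Every element of $M$ acts as the identity on $\mathbb Z_s$, which is therefore the trivial left module. Proposition 7.1 gives $\operatorname{Ext}^*_{\mathbb ZM}(\mathbb Z,\mathbb ZM)=0$.

The element $o=(1_s,0)$ satisfies $om=o$ for all $m\in M$. So the trivial right module $o\,\mathbb ZM$ is projective, and $M$ has the homology of a point. We conclude by Proposition 1.2 and Corollary 1.3. ∎

**Remark 7.3.** For any ring $k$, the functors $L_!$ and $L^*$ carry along a $k$-module structure. The same monoid thus gives an equivalence between $kM$-modules up to homology isomorphism and the non-negative derived category of $k$.

## 8. The local condition

*In this section, $A$ is a non-empty finite category. Presheaves take values in rational vector spaces, and $\otimes$ is the objectwise tensor product.*

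**Proposition 8.1.** *If a presheaf $F$ contains the constant presheaf $\mathbb Q$, there is a presheaf $X$ such that $F\otimes X$ is not acyclic.*

*Proof.* We may assume that idempotents split in $A$. Order the isomorphism classes of objects by the relation "is a retract of". The constant presheaf is not acyclic, so some simple presheaf is not acyclic.

Among the pairs consisting of a non-acyclic simple presheaf $S$ and a minimal object $a$ of its support, choose one with $a$ maximal. Every presheaf supported on objects $b>a$ is then acyclic, since it has a finite filtration by sums of acyclic simple presheaves.

A non-invertible endomorphism of $a$ has an idempotent power, which factors through a proper retract. It therefore acts nilpotently on $S(a)$. These endomorphisms span an ideal, on which the trace of this action vanishes. As $S(a)$ is simple, the ideal acts by zero. Consequently, if $h:b\to a$ is not a split epimorphism, then $h^*S(a)$ generates a subpresheaf which vanishes at $a$. So $h^*S(a)=0$.

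Let $X_a$ be the quotient of $\mathbb Q[A(-,a)]$ by the morphisms which are not split epimorphisms, and put $G=\operatorname{Aut}(a)$. For $Y=S$ and for $Y=F\otimes X_a$, we obtain a map
$$Y(a)\otimes_{\mathbb QG}X_a\to Y.$$
It is bijective at $a$, and both sides are supported on objects $b\geq a$. So it is a homology isomorphism.

For $Y=S$, the source is a summand of $X_a$. Hence $X_a$ is not acyclic. For $Y=F\otimes X_a$, the module $Y(a)=F(a)\otimes\mathbb QG$ is free and non-zero, so the source is a non-empty sum of copies of $X_a$. Hence $F\otimes X_a$ is not acyclic. ∎

*Proof of Theorem B.* Suppose that $L$ is a local test integrator, that is, it induces a weak test integrator on each slice [H1, §4.3]. Put $F=\operatorname{Hom}(L_0,\mathbb Q)$. This is the value of $L^*$ on the exact complex $\mathbb Q\to\mathbb Q$ in degrees $1,0$.

Suppose instead that $A$ is a local test category. Then $i_A^*(\Delta_1)$ is locally aspherical [M, Theorem 1.5.6]. In this case let $F$ be the kernel of $\mathbb Q[i_A^*(\Delta_1)]\to\mathbb Q$.

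In both cases $F$ contains $\mathbb Q$ and is acyclic on every slice $A/a$. The latter condition says that $F\otimes\mathbb Q[A(-,a)]$ is acyclic for all $a$. Taking free resolutions, we find that $F\otimes X$ is acyclic for every $X$. This contradicts Proposition 8.1. ∎
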